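# Shimura varieties with wild nebentypus: pointwise test functions for principal series types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haines and Rapoport proved that, for Shimura varieties of Drinfeld type with $\Gamma_1(p)$-level, an explicit central function computes the trace of Frobenius on nearby cycles at every point. We extend this pointwise formula from tame characters to characters of arbitrary depth, for all unramified groups and minuscule cocharacters, and for every lift of Frobenius. We also show that the formula is false at principal congruence level $p^m$ for $m\ge2$.

**Contents.** 1. Introduction. 2. Notation. 3. Deformation spaces and nearby cycles. 4. Principal series types. 5. Trace of Frobenius on nearby cycles. 6. Explicit formulas for the test function. 7. Counting points formula. 8. Principal congruence level.

## 1. Introduction

The method of Langlands and Kottwitz computes the local zeta factor of a Shimura variety by summing the trace of Frobenius on nearby cycles over the special fiber. The sum is then rewritten as
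$$\sum_{(\gamma_0;\gamma,\delta)}c(\gamma_0;\gamma,\delta)\,\mathrm O_\gamma(f^p)\,\mathrm{TO}_{\delta\sigma}(\phi_r).$$
The bad reduction at $p$ enters only through the *test function* $\phi_r$. Haines and Kottwitz conjecture that it can be drawn from the Bernstein center [H]. This can hold in two ways. In the weak form, the central function has the correct twisted orbital integrals. In the strong, *pointwise* form, it gives the trace at each point separately.

The pointwise form is known for parahoric level [HN, PZ, HRi, AGLR]. Haines and Rapoport [HR] proved it for the pro-unipotent radical of an Iwahori subgroup in the Drinfeld case. They split the nearby cycles according to the characters $\chi$ of $T(\mathbb F_p)$ and compute each summand by a central element of the Hecke algebra of $\chi$. Later work in depth zero includes [Ma, PR, Fu].

At deeper level, Scholze [Sc2, Sc3] defines test functions by means of deformation spaces, and the weak form is known in a number of cases [Sc1, Sc2, SS, CH]. The introduction of [HR] points out that a pointwise statement is missing from this theory. Our purpose is to prove one in positive depth.

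Let $G$ be a reductive group over $\mathbb Z_p$, with Borel pair $T\subset B$, and let $P$ be a standard parahoric subgroup of the hyperspecial subgroup $K$. Let $\mathscr S_P$ be one of the following integral models:

- the canonical model, with $P=K$, of a Shimura variety of Hodge type with $p>2$, or more generally of abelian type with $p>2$ and $\mathbf G=\mathbf G^c$ in the notation of [IKY];
- the moduli scheme of chains of isogenies of type $P$, for $G=\mathrm{GL}_n\times\mathbb G_m$ (any signature, any $p$) or $G=\mathrm{GSp}_{2g}$ ($p>2$).

The scheme $\mathcal A_0$ of [HR] is of the second kind.

Let $k_r=\mathbb F_q$, $q=p^r$, contain the residue field of the reflex field. Let $L_r=W(k_r)[1/p]$, and let $P_r\subset G(L_r)$ be the parahoric subgroup defined by $P$. A point $x\in\mathscr S_P(k_r)$ has a Frobenius element $\delta_x\in K_r\mu(p)K_r$, well defined up to $\sigma$-conjugation by $P_r$. Here $\mu$ is minuscule; it is the $\mu^*$ of [HR].

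Let $\tau\in W_{L_r}$ lift the geometric Frobenius, and let $\varpi\in L_r$ be the uniformizer attached to $\tau$ by class field theory. Let $z_\tau$ be any element of the Bernstein center of $G(L_r)$ which acts on each normalized principal series $i_B^G(\eta)$ by
$$q^{d/2}\sum_{\lambda\in W_0\mu,\ \sigma^r\lambda=\lambda}\eta(\lambda(\varpi)).\tag{1.0.1}$$
Here $W_0$ is the Weyl group and $d=\langle2\rho_B,\mu\rangle$. The average of $z_\tau$ over all $\tau$ is, on the principal series, the element proposed by Haines and Kottwitz.

To a smooth character $\chi$ of $T(\mathbb Z_p)$, Roche [Ro] attaches a subgroup $J$ of the Iwahori subgroup $I$, to which $\chi$ extends. For $\mathrm{GL}_2$ this pair is conjugate to $\Gamma_0(p^m)$ with a nebentypus character. Let $\chi_r$ be the composite of $\chi$ with the norm. Let $e_{\chi_r}$ be the function equal to $\chi_r^{-1}$ on $J_r$ and to zero elsewhere. Then
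$$\phi_{\tau,\chi}=z_\tau*e_{\chi_r}$$
lies in the center of the Hecke algebra $\mathcal H(G(L_r),J_r,\chi_r)$.

**Theorem 1.0.1.** *Let $\chi$ be a smooth character of $T(\mathbb Z_p)$, of any depth. Let $\mathbb L_\chi$ be the local system on the generic fiber of $\mathscr S_P$ attached to $\mathrm{Ind}_{J_1}^{P_1}\chi^{-1}$. Then for every $\tau$ and every $x\in\mathscr S_P(k_r)$,*
$$\mathrm{Tr}\big(\tau,R\Psi(\mathbb L_\chi)_x\big)=\sum_{\gamma\in P_r/J_r}\phi_{\tau,\chi}\big(\gamma^{-1}\delta_x\sigma(\gamma)\big).$$

Averaging over $\tau$ gives the semi-simple trace. If $\chi$ has depth zero, then $J=I$. For $\mathscr S_I=\mathcal A_0$ the sum then has one term, and we recover the pointwise formula and the centrality proved in [HR].

The test function remains explicit in any depth. In the Drinfeld case we omit the factor $\mathbb G_m$. Let $M\subset\mathrm{GL}_n$ be the Levi subgroup given by the level sets of $\chi=(\chi_1,\dots,\chi_n)$. Let $\tilde\chi$ be the character of $M(L_r)$ which extends $\chi_r$ and is trivial on all $\lambda(\varpi)$.

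**Proposition 1.0.2.** *In the Drinfeld case, $\phi_{\tau,\chi}$ is supported on the double cosets $J_rwJ_r$ with $w\in\mathrm{Adm}^M(\nu)$, where $\nu\in W_0\mu$ is $M$-dominant. For such $w$ and $g\in I_{M,r}wI_{M,r}$,*
$$\phi_{\tau,\chi}(g)=\tilde\chi(g)^{-1}(1-q)^{\ell_M(t_\nu)-\ell_M(w)}.$$

Theorem 1.0.1 is a special case of a local statement, which also covers exceptional groups. For a class function $h$ on $P_1$, let $\phi_{\tau,h}$ be the function on $G(L_r)$ given by the trace of $\tau$ on the cohomology of deformation spaces (§3.2). Let $\tilde h$ be the Shintani lift of $h$ to $P_r$.

Let $\mathcal I_r\subset C^\infty(P_r)$ be the two-sided ideal generated by the $e_\chi$, where $\chi$ now runs over all *allowable* characters of $T(W(k_r))$, not only norms. Every character is allowable unless $p=2$ and $G$ has a factor of type $B$, $C$ or $F_4$, or $p=3$ and $G$ has a factor $G_2$.

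**Theorem 1.0.3.** *Let $G$ be any reductive group over $\mathbb Z_p$, and $\mu$ any minuscule cocharacter defined over $L_r$. If $\tilde h\in\mathcal I_r$, then*
$$\phi_{\tau,h}=z_\tau*\tilde h$$
*as functions on $G(L_r)$.*

One would like this identity for all $h$, with $z_\tau$ extended suitably to the other Bernstein components. That statement is false. For $\mathrm{GL}_2$ the obstruction is visible in the explicit formula of [Sc1], and it is present for every group.

**Theorem 1.0.4.** *Let $r=1$, $P=K$, and let $\mu$ be non-central. Let $h$ be the characteristic function of the principal congruence subgroup of level $p^m$, with $m\ge2$. Then $\phi_{\tau,h}\ne z*\tilde h$ for every element $z$ of the Bernstein center which is non-zero on some unramified representation.*

So in positive depth some restriction on $h$ is necessary. We do not decide whether the identity holds for types of the non-principal components of $G(L_r)$. Nor do we treat ramified groups.

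The proof of Theorem 1.0.3 has three steps.

1. We replace the deformation space by a group scheme in characteristic $p$, using acyclic covers in the manner of Gleason's local model correspondences [Gl].
2. We compute the nearby cycles at level $J$ from their constant terms. This use of hyperbolic localization is due to Haines and Richarz [HRi], and appears for tame characters in [Fu]. The sheaves are modeled on those of [Ga, BFO, KS].
3. We pass from level $J$ to level $P$. In positive depth $P/J$ is not proper, and we must show that nothing is lost at infinity (Proposition 5.3.1). This is the step with no counterpart in depth zero.

The paper is laid out as follows. After fixing notation in §2, we carry out the first step in §3. In §4 we collect the group theory. The other two steps, and the proofs of Theorems 1.0.1 and 1.0.3, are in §5. Proposition 1.0.2 is proved in §6, the counting points formula in §7, and Theorem 1.0.4 in §8.

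## 2. Notation

Write $\mathcal O_r=W(k_r)$, let $C$ be a completed algebraic closure of $L_r$, and let $\sigma$ be the Witt vector Frobenius. Coefficients are $\bar{\mathbb Q}_\ell$, with $\ell\neq p$ and a fixed $\sqrt q$. Geometric Frobenius elements correspond to uniformizers. Let $U$ be the unipotent radical of $B$, and $N_T$ the normalizer of $T$. We take $\mu$ dominant.

Schemes in characteristic $p$ are replaced by their perfections, which does not affect étale sheaves. We regard $K$ as the group $R\mapsto G(W(R))$ over $\mathbb F_p$, with subgroups $I\subset P$. A subscript $r$ denotes $k_r$-points. Let $K^{(m)}$ be the $m$-th congruence subgroup. Boldface letters $\mathbf K,\mathbf P,\mathbf I,\mathbf J,\mathbf T,\mathbf U$ denote images in $K/K^{(m)}$, with $m$ sufficiently large.

For a complex $\mathcal A$ on $\mathbf K$ over $k_r$, let $f_{\mathcal A}$ be its trace function, viewed on $G(L_r)$ with support in $K_r$. We write $\mathcal A(g)$ for the pull-back along a morphism $g$ to $\mathbf K$.

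The *Lang torsor* over $\mathbf P$ has fiber $\{y:g\sigma(y)=y\}$ at $g$. A representation $\rho$ of $\mathbf P(\mathbb F_p)$ thus gives a local system $\mathbb L_\rho$ on $\mathbf P$, which we extend by zero to $\mathbf K$. Its trace function is $\tilde h$ for $h=\mathrm{tr}\,\rho$, where
$$\tilde h(g)=h\big(y^{-1}g\sigma(g)\cdots\sigma^{r-1}(g)\,y\big).$$
By Lang's theorem, $h\mapsto\tilde h$ is a bijection from class functions on $P_1$ to $\sigma$-class functions on $P_r$. For a function $f$ on $G(L_r)$, put
$$f^\natural(g)=\int_{P_r}f(\gamma^{-1}g\sigma(\gamma))\,d\gamma,\qquad\mathrm{vol}(P_r)=1.$$
The Bernstein center commutes with left and right translations, so $(z*f)^\natural=z*f^\natural$.

Let $Q=MV\supset T$ be a parabolic subgroup over $L_r$, with modulus $\Delta_Q$. Put $f^V(g)=\int_{V(L_r)}f(ug)\,du$. An element $z$ of the Bernstein center acts on normalized Jacquet modules through the element $z^M$ defined by $z^M(\pi)=z(i_Q^G\pi)$. Applying this to $C_c^\infty(G(L_r))$ gives
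$$(z*f)^V|_M=\Delta_Q^{1/2}\cdot z^M*\big(\Delta_Q^{-1/2}f^V|_M\big).\tag{2.0.1}$$
For $Q=B$ and $z=z_\tau$, applied to all right translates of $f$, this reads
$$(z_\tau*f)^U(g)=\sum_{\lambda\in W_0\mu,\ \sigma^r\lambda=\lambda}q^{d/2-\langle\rho_B,\lambda\rangle}f^U\big(\lambda(\varpi)^{-1}g\big).\tag{2.0.2}$$

## 3. Deformation spaces and nearby cycles

### 3.1. Two preliminaries

Let $\mathfrak o$ be the perfection of $k_r[[t]]$. Put $S=\operatorname{Spec}\mathfrak o$, with generic point $\eta$.

**Lemma 3.1.1.** *There are an embedding $\mathfrak o\subset\mathcal O_{C^\flat}$, with image fixed by $\tau$ and with $C^\flat$ a completed algebraic closure of $\operatorname{Frac}\mathfrak o$, and an element $\xi\in W(\mathfrak o)$, such that:*

*(i) $\xi$ generates the kernel of $W(\mathcal O_{C^\flat})\to\mathcal O_C$;*

*(ii) $\xi\equiv\varpi\bmod[t^{q-1}]$;*

*(iii) $\xi=\sigma^r(e)/e$ for a unit $e$ of $W(\operatorname{Frac}\mathfrak o)$.*

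*Proof.* Take the Lubin–Tate group with $[\varpi](X)=\varpi X+X^q$. Its division points are fixed by $\tau$, and a compatible system of primitive ones defines $t\in\mathcal O_{C^\flat}$. There is a unique lift $\omega\in W(\mathfrak o)$ of $t$ with $\sigma^r(\omega)=\varpi\omega+\omega^q$, cf. [KR, §1]. We index the system so that $\omega$ maps to a non-zero $\varpi$-division point in $\mathcal O_C$. Then $\xi'=\sigma^r(\omega)/\omega=\varpi+\omega^{q-1}$ satisfies (i).

Write $\xi'=[t^{q-1}]+\varpi u$. Since $u$ maps to $1$ in $W(k_r)$, Hensel's lemma gives $u=\sigma^r(u')/u'$ with $u'\in W(\mathfrak o)^\times$. Take $\xi=\xi'/u$ and $e=\omega/u'$. ∎

Let $U_\mu$ be the unipotent group on which $\mu$ has positive weights, and $Q_\mu^-$ the opposite parabolic subgroup. We use the standard description of the display group. Let $A$ be an $\mathcal O_r$-algebra and $\xi$ a non-zero-divisor in its radical. The pairs $(b,b')\in G(A)^2$ with $b\,\mu(\xi)=\mu(\xi)\,b'$ are exactly
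$$b=u^-\cdot\mu(\xi)u\mu(\xi)^{-1},\qquad b'=\mu(\xi)^{-1}u^-\mu(\xi)\cdot u,\tag{3.1.1}$$
with unique $u^-\in Q^-_\mu(A)$ and $u\in U_\mu(A)$. In particular such pairs lift along complete thickenings of $A$.

### 3.2. The function $\phi_{\tau,h}$

Let $\delta\in K_r\mu(p)K_r$, and let $\epsilon\in\mathfrak o$ satisfy $|t^{q-1}|\le|\epsilon|<1$. For an affinoid perfectoid $(R,R^+)$ over $C^\flat$, put $A=W(R^+)$. Let $K_\epsilon$ be the kernel of $G(A)\to G(A/[\epsilon])$, and let $P_\epsilon=K_\epsilon\cap P(R^+)$. Define
$$X_{\delta,\epsilon}(R,R^+)=\big\{g\in G(A)\mu(\xi)G(A):\ g\equiv\delta\bmod[\epsilon],\ g\in P(R)\big\}\big/\ \sigma\text{-conjugation by }P_\epsilon.$$
The congruence is meant in $G((A/[\epsilon])[1/p])$. The last condition makes sense because $\xi$ is a unit in $W(R)$.

For $P=K$ this is the set of deformations over $A$ of the $G$-Breuil–Kisin module $\delta$ over $A/[\epsilon]$. Indeed, the torsors involved are trivial, being so modulo $[\epsilon]$. Ito [It, Theorems 1.1.3 and 1.1.7] shows that $\delta$ has a universal deformation over $\mathcal O_r[[u_1,\dots,u_d]]$. He also shows that deformations over each $A/[\epsilon]^n$ correspond to points with all $u_i$ divisible by $\epsilon^\sharp$. Passing to the limit over $n$, we see that $X_{\delta,\epsilon}$ is a closed polydisc over $C$.

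For general $P$, the choice of a Frobenius-stable flag of type $P$ modulo $p$ defines a finite étale cover of this polydisc. Then $X_{\delta,\epsilon}$ is the open subset where the flag is congruent to the standard one modulo $\epsilon$.

Put $X_\delta=\bigcup_\epsilon X_{\delta,\epsilon}$. The Lang torsor of $g$ gives local systems $\mathbb L_\rho$ on $X_\delta$. For $h=\mathrm{tr}\,\rho$ we define
$$\phi_{\tau,h}(\delta)=\mathrm{Tr}\big(\tau,R\Gamma(X_\delta,\mathbb L_\rho)\big).$$
The cohomology is finite-dimensional by Proposition 3.4.1 below. We extend the definition linearly in $h$, and by zero outside $K_r\mu(p)K_r$. This is Scholze's construction [Sc3].

### 3.3. The Shimura varieties

We use the following theorem of Berkovich [Be, §3]. For a scheme of finite type over a henselian trait and a constructible sheaf on its generic fiber, the stalk of the nearby cycles at a closed point is the cohomology of the geometric tube of that point.

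**Proposition 3.3.1.** *For the models of the Introduction and $x\in\mathscr S_P(k_r)$,*
$$\mathrm{Tr}\big(\tau,R\Psi(\mathbb L_\rho)_x\big)=\phi_{\tau,\mathrm{tr}\,\rho}(\delta_x).$$

*Proof.* The model $\mathscr S_K$ carries a prismatic $G$-torsor with Frobenius of type $\mu$. Its étale realization is the torsor of level structures, and over each complete local ring it is a universal deformation. For abelian type and $p>2$ this is proved in [IKY]. For $\mathrm{GL}_n\times\mathbb G_m$ it follows from the Serre–Tate theorem and [It, §6]. By definition $\delta_x$ is the Frobenius of the fiber of this torsor at $x$. So for $P=K$ the tube of $x$ is $X_{\delta_x}$.

For general $P$, let $C'\supset C$ be complete and algebraically closed. A chain of isogenies over $\mathcal O_{C'}$ gives a chain of prismatic Dieudonné modules, hence a flag modulo $p$ over $\mathcal O_{C'^\flat}$. Its generic fiber is the flag given by the level structure. Its special fiber is the flag of Dieudonné modules of the reduction, and this determines the reduced chain. Hence the tube of $x$ and $X_{\delta_x}$ have the same rank one points. Both are overconvergent open subsets, so they coincide. Now apply Berkovich's theorem. ∎

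### 3.4. Passage to characteristic $p$

Let $\mathcal A$ be a constructible complex on $\mathbf K$ over $k_r$. Since $\mu(\xi)$ defines a point of $\mathbf T(\eta)$, we can form the complex $\mathcal A(g_1\mu(\xi)g_2)$ on the generic fiber of $\mathbf K^2\times S$. For $\bar g_1,\bar g_2\in K_r$, put
$$\Psi_{\mathcal A}\big(\bar g_1\mu(\varpi)\bar g_2\big)=\mathrm{Tr}\Big(\tau,\ R\Psi\big(\mathcal A(g_1\mu(\xi)g_2)\big)_{(\bar g_1,\bar g_2)}\Big),$$
and extend $\Psi_{\mathcal A}$ by zero to $G(L_r)$.

This is well defined. Two factorizations of the same element differ by a pair $(b,b')$ as in (3.1.1) for $(\mathcal O_r,\varpi)$. The same $u^-$ and $u$ give a pair for $(W(\mathfrak o),\xi)$. Translation by this pair is an automorphism of $\mathbf K^2\times S$ which preserves $g_1\mu(\xi)g_2$.

**Proposition 3.4.1.** *Let $\delta=\bar g_1\mu(\varpi)\bar g_2$. Then $R\Gamma(X_\delta,\mathbb L_\rho)$ is $\tau$-equivariantly isomorphic to the stalk of $R\Psi(\mathbb L_\rho(g_1\mu(\xi)g_2))$ at $(\bar g_1,\bar g_2)$. In particular $\phi_{\tau,\mathrm{tr}\,\rho}=\Psi_{\mathbb L_\rho}$.*

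*Proof.* Let $\tilde X_\epsilon$ be the functor of pairs $(g_1,g_2)\in\bar g_1K_\epsilon\times\bar g_2K_\epsilon$ such that $g=g_1\mu(\xi)g_2$ lies in $P(R)$. Let $H_\epsilon$ be the group of pairs (3.1.1) lying in $K_\epsilon^2$. Then $P_\epsilon\times H_\epsilon$ acts on $\tilde X_\epsilon$ by
$$(g_1,g_2)\longmapsto\big(\gamma^{-1}g_1b,\ b'^{-1}g_2\sigma(\gamma)\big).$$
The orbits are the fibers of $\tilde X_\epsilon\to X_{\delta,\epsilon}$. This map is surjective on $(R,R^+)$-points, because pairs (3.1.1) lift from $A/[\epsilon]$ to $A$.

The action is free. Suppose $\gamma=g\sigma(\gamma)g^{-1}$ and $\gamma\equiv1\bmod[\epsilon^{p^i}]$. Since $\xi$ is a non-zero-divisor modulo $[\epsilon^{p^{i+1}}]$, we get $\gamma\equiv1\bmod[\epsilon^{p^{i+1}}]$. By induction $\gamma=1$.

On the other hand, let $Y_\epsilon$ be the image of $\tilde X_\epsilon$ in the analytification of $\mathbf K^2$ over $C^\flat$. Then $\tilde X_\epsilon\to Y_\epsilon$ is a torsor under $(K_\epsilon\cap K^{(m)})^2$.

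In étale coordinates at the identity, each of the groups $P_\epsilon$, $H_\epsilon$ and $K_\epsilon\cap K^{(m)}$ is a product of copies of $[\epsilon]W(R^+)\cong(R^+)^{\mathbb N}$. So each is a countable product of closed discs. Pull-back along a torsor under such a group preserves cohomology with $\ell$-power torsion coefficients. This follows from the acyclicity of the disc, together with continuity and quasi-compact base change [Sc4, §§14, 17].

The two local systems have the same pull-back to $\tilde X_\epsilon$. Therefore
$$R\Gamma(X_{\delta,\epsilon},\mathbb L_\rho)\cong R\Gamma\big(Y_\epsilon,\mathbb L_\rho(g_1\mu(\xi)g_2)\big),$$
compatibly with $\tau$ and with $\epsilon$. The union of the $Y_\epsilon$ is the intersection of the tube of $(\bar g_1,\bar g_2)$ with the closed support of the sheaf. Take the limit over $\epsilon$ and apply Berkovich's theorem over $S$. ∎

## 4. Principal series types

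### 4.1. The group $J_\chi$

On a connected commutative group over $k_r$, multiplicative local systems correspond to characters of the group of rational points. Over $\bar{\mathbb F}_p$, the non-trivial ones on $\mathbb G_a$ are the Artin–Schreier sheaves $\mathrm{AS}(\kappa\zeta)$, where $\zeta$ is the coordinate and $\kappa\ne0$.

Let $\chi$ be a smooth character of $T(\mathcal O_r)$. Let $\mathcal L_\chi$ be the multiplicative local system on $T(W)$ with trace function $\chi^{-1}$. For an absolute root $\alpha$, let $c(\alpha)$ be the least integer $c\ge0$ such that $\mathcal L_\chi$ is trivial on $\alpha^\vee(1+p^{c+1}W)$. We call $\chi$ *allowable* if
$$c(\beta)\le\max_ic(\alpha_i)\quad\text{whenever a root }\beta\text{ is an integral combination of roots }\alpha_i.\tag{4.1.1}$$
In this situation $e\beta^\vee\in\sum\mathbb Z\alpha_i^\vee$, where $e\in\{1,2,3\}$ is the ratio of squared root lengths in the simple factor of $\beta$. So (4.1.1) is automatic when $p$ divides none of these ratios. This covers all the models of the Introduction. From now on all characters are allowable.

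Choose a point $v$ of the apartment such that $0<\alpha(v)<1/2$ for all $\alpha>0$, and the numbers $\alpha(v)$ are distinct. For an affine root $a=\alpha+l$, put $c(a)=c(\alpha)$ and $u_a(y)=u_\alpha(p^ly)$, and let $U_a=u_a(W)$. The values $a(v)$ are distinct and do not lie in $\frac12\mathbb Z$.

Let $J=J_\chi\subset I$ be generated by $T(W)$ and the $U_a$ with $a(v)>c(a)/2$. It is defined over $k_r$. By (4.1.1) it is the group of a concave function. Hence it is connected, and it has an Iwahori decomposition for each parabolic subgroup containing $T$ [BT, 6.4.9].

Let $\bar T$ be the quotient of $T(W)$ by the groups $\alpha^\vee(1+p^{c(\alpha)+1}W)$ and a deep congruence subgroup. The projection to the torus is a homomorphism
$$\vartheta:J\to\bar T$$
which kills the root subgroups (loc. cit.; cf. [Ro, §3]). Through $\vartheta$ we regard $\mathcal L_\chi$ and $\chi$ as defined on $J$ and $J_r$.

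### 4.2. A chain of subgroups from $I$ to $J$

In this subsection we work over $\bar{\mathbb F}_p$. Let $c\ge1$ be an integer, and let $s=a(v)$ for an affine root $a$ with $0<s<c/2$. Put $T_c=T(W)\cap K^{(c)}$. Define two groups, each generated by the indicated torus part and by the $U_b$ satisfying the indicated inequalities:

| | torus part | $c(b)<c$ | $c(b)=c$ | $c(b)>c$ |
|---|---|---|---|---|
| $J_{c,s}$ | $T(W)$ | $b(v)>0$ | $b(v)\ge s$ | $b(v)>c(b)/2$ |
| $D_{c,s}$ | $T_c$ | $b(v)>c$ | $b(v)\ge c-s$ | $b(v)>c(b)/2$ |

Let $J^+_{c,s}$ be defined like $J_{c,s}$, with $b(v)>s$ in the middle column. By (4.1.1), both $J_{c,s}$ and $J^+_{c,s}$ come from concave functions. They are equal if $c(a)\neq c$. If $c(a)=c$, the elements $u_a([y])$ represent both the left and the right cosets of $J^+_{c,s}$ in $J_{c,s}$.

Let $c$ decrease from a large value to $1$, and for each $c$ let $s$ increase. Then the $J_{c,s}$ form a finite chain from $I$ down to $J$, in which the successor of $J_{c,s}$ is $J^+_{c,s}$. Listing the steps with $c(a)=c$ as $a_1,\dots,a_N$, we get an isomorphism
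$$\mathbb A^N\xrightarrow{\ \sim\ }I/J,\qquad(y_i)\mapsto u_{a_1}([y_1])\cdots u_{a_N}([y_N])\,J.\tag{4.2.1}$$

**Lemma 4.2.1.** *The group $D=D_{c,s}$ is contained in $J$ and normalized by $J_{c,s}$. Conjugation by $J^+_{c,s}$ preserves $\vartheta|_D$. If $c(a)=c$, conjugation by $u_a(y)$ preserves $\vartheta$ on $T_c$ and on each generating $U_b\subset D$ with $b\ne c-a$, and*
$$\vartheta\big(u_a(y)\,u_{c-a}(\zeta)\,u_a(y)^{-1}\big)=\alpha^\vee(1+p^cy\zeta).$$

*Proof.* The inclusion is clear, and so is the effect of $T(W)$. Let $U_b$ be a generator of $J_{c,s}$. Its commutators with $T_c$ lie in $U_{b+c}\subset D$. Let $U_{b'}$ be a generator of $D$, and put $c^*=\max(c(b),c(b'))$.

Suppose first that $b$ and $b'$ do not have opposite gradients. The commutators lie in the product of the $U_{b''}$ with $b''=ib+jb'$ and $i,j\ge1$. We must check that $U_{b''}\subset D$. By (4.1.1) we have $c(b'')\le c^*$. Moreover, $c(b'')<c^*$ is possible only if $c(b)=c(b')$, or if the root with the larger $c(\cdot)$ has coefficient at least $2$.

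- If $c^*>c$, then $b''(v)>c^*/2$. If also $c(b'')<c^*$, then $b''(v)>c^*$.
- If $c^*\le c$ and $c(b')<c$, then $b''(v)>c$.
- If $c^*=c(b')=c$, then $b''(v)>c-s$. If also $c(b'')<c$, then $c(b)=c$ or $j\ge2$, and in either case $b''(v)>c$.

Thus $U_{b''}\subset D$ in all cases.

Suppose next that the gradients are $\beta$ and $-\beta$, and put $l=b+b'\in\mathbb Z$. A computation in $\mathrm{SL}_2$ gives
$$u_b(y)u_{b'}(\zeta)u_b(y)^{-1}\in U_{b'}\cdot\beta^\vee(1+p^ly\zeta)\cdot U_{b+l}.$$
From the table, $l\ge\max(c,c(\beta))$. So all three factors lie in $D$. Also $l>c(\beta)$, unless $c(\beta)=c$, $b=a$ and $b'=c-a$. Since $\vartheta$ kills the root subgroups, the lemma follows. ∎

### 4.3. Functions are determined by their constant terms

Let $\chi,\chi'$ be two characters, with groups $J,J'$. Let $\mathcal H(\chi,\chi')$ be the space of compactly supported functions on $G(L_r)$ such that
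$$f(jgj')=\chi(j)^{-1}f(g)\chi'(j')^{-1}\qquad(j\in J_r,\ j'\in J'_r).$$

We use the following consequence of the Iwahori decomposition. Let $Q=MV\supset T$ be a parabolic subgroup, and let $J''$ be a conjugate of $J'$ under $N_T$. For $u\in V$ and $g,g'\in M$,
$$ug\in Jg'J''\ \Longrightarrow\ u\in(J\cap V)\cdot g(J''\cap V)g^{-1}.\tag{4.3.1}$$
Indeed $Jg'J''\subset(J\cap V)\,\bar Q\,(J''\cap V)$, where $\bar Q$ is the opposite parabolic subgroup, and $V\cap\bar Q=1$.

For $\chi=\chi'$ and split groups, part (i) below is due to Howe [Ho] and Roche [Ro], the latter under some conditions on $p$. We give a proof, along the lines of the intertwining argument of [Yu], in the form that we need.

**Proposition 4.3.1.** *Let $f\in\mathcal H(\chi,\chi')$.*

*(i) The function $f$ is supported on double cosets $J_rnJ'_r$ with $n\in N_T(L_r)$ and ${}^n\chi'=\chi$.*

*(ii) If $f^U(n)=0$ for all $n\in N_T(L_r)$, then $f=0$.*

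*Proof.* (i) Let $f(g)\ne0$. Let $H$ be the identity component of $J\cap gJ'g^{-1}$, taken modulo a deep congruence subgroup. The local system
$$\mathcal L_\chi(j)\otimes\mathcal L_{\chi'}(g^{-1}jg)^{-1}\tag{4.3.2}$$
on $H$ has trivial trace function. It comes from $H/[H,H]$, whose rational points lift to $H$ by Lang's theorem. So it is trivial.

We now work over $\bar{\mathbb F}_p$. By the Bruhat–Tits decomposition, $g\in InI$ for some $n$ in the normalizer. We descend the chain of §4.2, assuming $g\in J_{c,s}nJ'_{c,s}$ and proving $g\in J^+_{c,s}nJ'^+_{c,s}$. Primes refer to $\chi'$.

We use only that (4.3.2) is trivial on connected subvarieties of $D\cap gD'g^{-1}$ through $1$. By Lemma 4.2.1, this property is unchanged if $g$ is multiplied by $J^+_{c,s}$ on the left or by $J'^+_{c,s}$ on the right. So we may assume
$$g=u_a(y)\,n\,u_a(y').$$
Here $y,y'$ are Teichmüller elements, with $y=0$ unless $c(a)=c$, and $y'=0$ unless $c'(a)=c$.

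Restrict (4.3.2) to $u_a(y)T_cu_a(y)^{-1}$. This shows that $\mathcal L_\chi$ and ${}^n\mathcal L_{\chi'}$ agree on $T_c$. Hence $c(b)=c$ if and only if $c'(n^{-1}b)=c$.

Suppose $y\ne0$, and put $b=n^{-1}a$.

- If $b(v)\ge s$, then $n^{-1}u_a(y)n\in J'_{c,s}$, and we can move this factor to the right.
- If $b(v)<s$, then $U_{c-b}\subset D'$ and $c-b\ne c-a$. Consider the curve $j=u_a(y)u_{c-a}([\zeta])u_a(y)^{-1}$. On it, $\vartheta(j)=\alpha^\vee(1+p^cy[\zeta])$ and $\vartheta'(g^{-1}jg)=1$. So (4.3.2) is a non-trivial Artin–Schreier sheaf on this curve, a contradiction.

Thus we may assume $y=0$. Suppose $y'\ne0$, and put $b=na$.

- If $b(v)>s$, then $nu_a(y')n^{-1}\in J^+_{c,s}$, and we are done.
- If $b(v)\le s$, the curve $j=nu_{c-a}([\zeta])n^{-1}$ lies in $D$. On it, $\vartheta(j)=1$ and $\vartheta'(g^{-1}jg)=\alpha^\vee(1-p^cy'[\zeta])$. This is again a contradiction.

At the end of the chain we have $g\in JnJ'$. Since $g$ is rational, we may take $n\in N_T(L_r)$. The group $J\cap nJ'n^{-1}$ is connected, so $g\in J_rnJ'_r$ by Lang's theorem. Finally, $f(n)\ne0$ forces ${}^n\chi'=\chi$.

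(ii) Suppose $f\neq0$. Choose $n$ with $f(n)\ne0$ whose class in the Iwahori–Weyl group is maximal for the Bruhat order. If $un\in I_rn'I_r$ with $u\in U(L_r)$, then $n\le n'$, as one sees by contracting $u$ with a regular cocharacter. So by (i), $f(un)\ne0$ implies $un\in J_rnJ'_r$.

By (4.3.1), such $u$ lie in $(J\cap U)(nJ'n^{-1}\cap U)$, and on this set $f(un)=f(n)$. Hence $f^U(n)$ is a positive multiple of $f(n)$, a contradiction. ∎

## 5. Trace of Frobenius on nearby cycles

### 5.1. Standard sheaves

Fix $\chi$, and let $\chi'=\chi\circ\sigma^{-1}$. Then $J'=\sigma(J)$ and $\sigma^*\mathcal L_{\chi'}\cong\mathcal L_\chi$. Let $n\in N_T(\mathcal O_r)\cap P_r$ satisfy ${}^n\chi'=\chi$. The formula
$$jnj'\longmapsto\vartheta(j)\cdot n\vartheta'(j')n^{-1}$$
defines a morphism $\mathbf Jn\mathbf J'\to\bar T$. Let $\mathcal E=\mathcal E_n$ be the pull-back of $\mathcal L_\chi$, extended by zero to $\mathbf K$. It satisfies
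$$\mathcal E(jgj')\cong\mathcal L_\chi(j)\otimes\mathcal E(g)\otimes\mathcal L_{\chi'}(j').\tag{5.1.1}$$
By Proposition 4.3.1(i), the functions $f_{\mathcal E_n}$ span the space of elements of $\mathcal H(\chi,\chi')$ supported in $P_r$.

### 5.2. The formula at level $J$

We use the following theorem of Richarz [Ri, Theorem 3.3]. Let $X$ be affine of finite type over a henselian trait, with an action of $\mathbb G_m$. Let $i:X^+\to X$ be the attractor, and $\mathrm{pr}:X^+\to X^0$ its projection to the fixed locus. Then on equivariant complexes, the functor $R\mathrm{pr}_!\,i^*$ commutes with nearby cycles.

**Proposition 5.2.1.** *We have $\Psi_{\mathcal E}=z_\tau*f_{\mathcal E}$.*

*Proof.* Translating $g_1$ and $g_2$ by elements of $J_r$ and $J'_r$, we see from (5.1.1) that $\Psi_{\mathcal E}\in\mathcal H(\chi,\chi')$. The same holds for $z_\tau*f_{\mathcal E}$. By Proposition 4.3.1(ii), it suffices to compare constant terms at the elements $\lambda(\varpi)n_0$, where $\lambda$ is a cocharacter over $L_r$ and $n_0\in N_T(\mathcal O_r)$. We normalize $\mathrm{vol}\,U(\mathcal O_r)=1$.

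Since $\mu$ is minuscule, $K_r\mu(p)K_r$ is the union of the sets $U(\mathcal O_r)\lambda(\varpi)K_r$ over the $\sigma^r$-fixed $\lambda\in W_0\mu$. For any other $\lambda$, both constant terms vanish.

Let $\lambda\in W_0\mu$ be $\sigma^r$-fixed. The elements $u$ with $u\lambda(\varpi)\in K_r\mu(p)K_r$ form the set
$$U(\mathcal O_r)\cdot\lambda(\varpi)U(\mathcal O_r)\lambda(\varpi)^{-1}.$$
Its volume is $q^{d/2-\langle\rho_B,\lambda\rangle}$, the exponent being the number of $\alpha>0$ with $\langle\alpha,\lambda\rangle=-1$. In view of (2.0.2), we are reduced to proving
$$\sum_{u_1,u_2\in\mathbf U(k_r)}\Psi_{\mathcal E}\big(u_1\lambda(\varpi)u_2n_0\big)=\sum_{u_1,u_2\in\mathbf U(k_r)}f_{\mathcal E}(u_2n_0).\tag{5.2.1}$$

Put $\mathcal G=\mathcal E(g_1\lambda(\xi)g_2n_0)$ on $\mathbf K^2_\eta$. As $\lambda$ is conjugate to $\mu$ under $N_T(\mathcal O_r)$, the trace formula shows that the left side of (5.2.1) is the trace of $\tau$ on $R\Gamma_c(\mathbf U^2,R\Psi\mathcal G)$.

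Let $\mathbb G_m$ act on both factors of $\mathbf K^2$ by conjugation, through the Teichmüller lift of $(q-1)\cdot2\rho_B^\vee$. By (5.1.1), $\mathcal G$ is equivariant; the factor $q-1$ trivializes the Kummer sheaves that arise. The fixed locus is $\mathbf T^2$, and the attractor is $(\mathbf T\mathbf U)^2$. By Richarz's theorem, $R\Gamma_c(\mathbf U^2,R\Psi\mathcal G)$ is the stalk at $(1,1)$ of $R\Psi(R\mathrm{pr}_!\,i^*\mathcal G)$.

On the generic fiber $\lambda(\xi)$ normalizes $\mathbf U$. After a change of the variables $u_1,u_2$, we may therefore write $i^*\mathcal G$ as
$$\mathcal E\big(t_1t_2\lambda(\xi)\,u_2n_0\big)\cong\mathcal L_\chi(t_1t_2)\otimes\mathcal L_\chi(\lambda(\xi))\otimes\mathcal E(u_2n_0).$$
By Lemma 3.1.1(iii), $\lambda(\xi)=\sigma^r(\lambda(e))\lambda(e)^{-1}$. So $\mathcal L_\chi(\lambda(\xi))$ is the trivial sheaf on $\eta$. Hence
$$R\mathrm{pr}_!\,i^*\mathcal G\cong\mathcal L_\chi(t_1t_2)\otimes R\Gamma_c\big(\mathbf U^2,\mathcal E(u_2n_0)\big).$$
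This is the pull-back of a lisse complex on $\mathbf T^2$ over $k_r$. The trace of $\tau$ on its nearby cycles at $(1,1)$ is thus the right side of (5.2.1). ∎

### 5.3. Vanishing at infinity

By (5.1.1), the sheaf $\mathcal E(\gamma^{-1}g\sigma(\gamma))$ on $\mathbf K\times\mathbf P$ is invariant under right translation of $\gamma$ by the connected group $\mathbf J$. So it descends to $\mathbf K\times\mathbf P/\mathbf J$. Let $\mathcal M$ be its direct image with compact supports on $\mathbf K$.

**Proposition 5.3.1.** *For all $\delta\in G(L_r)$,*
$$\Psi_{\mathcal M}(\delta)=\sum_{\gamma\in P_r/J_r}\Psi_{\mathcal E}\big(\gamma^{-1}\delta\sigma(\gamma)\big).$$

*Proof.* Let $\pi:\mathbf K^2\times\mathbf P/\mathbf J\to\mathbf K^2$ be the projection. On the generic fiber, put
$$\mathcal F=\mathcal E\big(\gamma^{-1}g_1\mu(\xi)g_2\sigma(\gamma)\big),\qquad\text{so that}\quad R\pi_!\mathcal F=\mathcal M(g_1\mu(\xi)g_2).$$
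Pull back to $\mathbf K^2\times\mathbf P$ and apply the automorphism $(g_1,g_2,\gamma)\mapsto(\gamma^{-1}g_1,g_2\sigma(\gamma),\gamma)$. By smooth base change, the trace of $\tau$ on $R\Psi\mathcal F$ at a rational point $(\bar g_1,\bar g_2,\gamma)$ is $\Psi_{\mathcal E}(\gamma^{-1}\delta\sigma(\gamma))$, where $\delta=\bar g_1\mu(\varpi)\bar g_2$. By the trace formula on $\mathbf P/\mathbf J$, it remains to show that
$$R\pi_!R\Psi\mathcal F\longrightarrow R\Psi R\pi_!\mathcal F$$
is an isomorphism. This can be checked over $\bar{\mathbb F}_p$.

Since $\mathbf P/\mathbf I$ is proper, we may replace $\pi$ by the projection to $\mathbf K^2\times\mathbf P/\mathbf I$. We work over an open set $O\subset\mathbf P/\mathbf I$ with a section $\gamma_0:O\to\mathbf P$. By (4.2.1), its preimage in $\mathbf P/\mathbf J$ is $O\times\mathbb A^N$, with
$$\gamma=\gamma_0\,u_{a_1}([y_1])\cdots u_{a_N}([y_N]).$$
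Embed $\mathbb A^N$ in $(\mathbb P^1)^N$, and let $\bar{\mathcal F}$ be the extension of $\mathcal F$ by zero. By proper base change, it suffices to prove that $R\Psi\bar{\mathcal F}$ vanishes at every boundary point $x$.

Let $i$ be the first index with $y_i(x)=\infty$. Let $\Omega$ be the open neighborhood of $x$ on which $y_1,\dots,y_{i-1}$ are finite. Put $a=a_i$, and let $(c,s)$ be the corresponding step of the chain. Away from the boundary we have
$$\gamma=\gamma'\,u_a([y_i])\,\gamma'',\qquad\gamma''\in J^+_{c,s},$$
where $\gamma'$ is regular on all of $\Omega$. Hence
$$g_1\longmapsto\gamma'\,u_{c-a}([\zeta])\,\gamma'^{-1}g_1$$
defines an automorphism $\iota$ of $\Omega\times\mathbb A^1_\zeta$ over $S$, which is the identity for $\zeta=0$. It multiplies the argument of $\mathcal E$ on the left by
$$\gamma''^{-1}u_a([y_i])^{-1}u_{c-a}([\zeta])\,u_a([y_i])\,\gamma''.$$
By Lemma 4.2.1, this element lies in $J$, and its image under $\vartheta$ is $\alpha^\vee(1-p^c[y_i\zeta])$. Since $c(\alpha)=c$, we obtain from (5.1.1)
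$$\iota^*\mathrm{pr}_\Omega^*\bar{\mathcal F}\cong\mathrm{pr}_\Omega^*\bar{\mathcal F}\otimes\overline{\mathrm{AS}}(\kappa y_i\zeta),\qquad\kappa\ne0.\tag{5.3.1}$$
Here the bar denotes extension by zero to $y_i=\infty$.

The nearby cycles of the left side of (5.3.1) at $(x,0)$ are $(R\Psi\bar{\mathcal F})_x$. For the right side we use the theorem of Katz and Laumon [La, 1.3.1.2]: the projection $\mathbb P^1_y\times\mathbb A^1_\zeta\to\mathbb P^1_y$ is universally strongly locally acyclic relative to $\overline{\mathrm{AS}}(\kappa y\zeta)$. The same then holds for $\mathrm{pr}_\Omega$. By [Il, 2.10], the nearby cycles of the right side are
$$\mathrm{pr}_\Omega^*R\Psi\bar{\mathcal F}\otimes\overline{\mathrm{AS}}(\kappa y_i\zeta).$$
This vanishes at $(x,0)$, because $y_i(x)=\infty$. ∎

### 5.4. End of the proof

The complex $\mathcal M$ is supported on $\mathbf P$, and its cohomology sheaves are equivariant for $\sigma$-conjugation by $\mathbf P$. This action is transitive, with stabilizer $\mathbf P(\mathbb F_p)$ at $1$. Therefore
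$$\mathcal H^i\mathcal M=\bigoplus_\rho\mathbb L_\rho\otimes V^i_\rho,$$
where the $V_\rho^i$ are representations of the Galois group of $k_r$. Put
$$h_{\mathcal E}=\sum_{i,\rho}(-1)^i\,\mathrm{Tr}(\mathrm{Frob},V^i_\rho)\,\mathrm{tr}\,\rho.$$
The trace formula gives
$$\tilde h_{\mathcal E}=f_{\mathcal M}=[P_r:J_r]\,f_{\mathcal E}^\natural.$$
Propositions 3.4.1, 5.3.1 and 5.2.1, in this order, give
$$\phi_{\tau,h_{\mathcal E}}=\Psi_{\mathcal M}=[P_r:J_r]\,\Psi_{\mathcal E}^\natural=[P_r:J_r]\,(z_\tau*f_{\mathcal E})^\natural=z_\tau*\tilde h_{\mathcal E}.\tag{5.4.1}$$

*Proof of Theorem 1.0.3.* By (5.4.1) and linearity, it suffices to show that the $f_{\mathcal E}^\natural$ span $\mathcal I_r^\natural$, since $\tilde h=\tilde h^\natural$.

The ideal $\mathcal I_r$ is spanned by the functions $g\mapsto e_\chi(bgb')$ with $b,b'\in P_r$. Such a function has the same average $(\cdot)^\natural$ as $f(g)=e_\chi(g\sigma(b)b')$. Averaging $f$ over $\sigma$-conjugation by $J_r$ does not change $f^\natural$. The result is an element of $\mathcal H(\chi,\chi\circ\sigma^{-1})$ supported in $P_r$. By §5.1, it is a linear combination of the $f_{\mathcal E_n}$. ∎

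*Proof of Theorem 1.0.1.* Apply (5.4.1) to the character $\chi_r$ and $n=1$. Here $J$ and $\mathcal L_{\chi_r}$ are defined over $\mathbb F_p$, and $f_{\mathcal E}=e_{\chi_r}$.

The support of $\mathcal E(\gamma^{-1}g\sigma(\gamma))$ in $\mathbf P\times\mathbf P/\mathbf J$ is the quotient of the Lang torsor by $\mathbf J(\mathbb F_p)$. On it, the sheaf is the one attached to $\chi^{-1}$. Thus $\mathcal M=\mathbb L_\rho$ for $\rho=\mathrm{Ind}_{J_1}^{P_1}\chi^{-1}$. The theorem now follows from Proposition 3.3.1. ∎

**Remark 5.4.1.** For $n\notin T$, the stalk $\mathcal M_1$ is the cohomology of a Deligne–Lusztig variety of possibly higher level. So Theorem 1.0.3 also applies to class functions which are not of principal series type over $\mathbb Q_p$. For example, when $G=\mathrm{GL}_2$ and $r=2$, it applies to the cuspidal characters of $\mathrm{GL}_2(\mathbb F_p)$.

## 6. Explicit formulas for the test function

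### 6.1. Descent to a Levi subgroup

Let $\chi$ be a character of $T(\mathcal O_r)$, and put $\phi=z_\tau*e_\chi$.

**Proposition 6.1.1.** *Let $Q=MV\supset T$ be a parabolic subgroup over $L_r$. Assume that $M$ contains the stabilizer of $\chi$ in $N_T(L_r)$, and put $J_V=J_r\cap V(L_r)$. Then $\phi$ is supported on $J_rM(L_r)J_r$, and for $g\in M(L_r)$,*
$$\phi(g)=\Delta_Q(g)^{1/2}\,\frac{\mathrm{vol}(J_V)}{\mathrm{vol}(J_V\cdot gJ_Vg^{-1})}\,\big(z_\tau^M*e_\chi|_M\big)(g).$$

*Proof.* The support is given by Proposition 4.3.1(i). By (4.3.1), $\phi^V(g)=\mathrm{vol}(J_V\cdot gJ_Vg^{-1})\,\phi(g)$. Likewise $e_\chi^V|_M=\mathrm{vol}(J_V)\,e_\chi|_M$. Substitute these in (2.0.1). ∎

**Corollary 6.1.2.** *Suppose that the stabilizer of $\chi$ in $N_T(L_r)$ is $T(L_r)$. Then $\phi$ is supported on the sets $J_r\lambda(\varpi)J_r$, for $\sigma^r$-fixed $\lambda\in W_0\mu$, and $\phi(\lambda(\varpi))=1$.*

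*Proof.* Take $M=T$. To evaluate $\phi$ at $\lambda(\varpi)$, choose a Borel subgroup $Q$ for which $\lambda$ is dominant. The ratio of volumes is then $1$, and $\Delta_Q(\lambda(\varpi))^{1/2}=q^{-d/2}$. ∎

For such characters, the traces in Theorem 1.0.1 at Iwahori level vanish outside the maximal Kottwitz–Rapoport strata.

### 6.2. General linear groups

Let $G=\mathrm{GL}_n$, with $\mu$ of any signature. Take $M$ and $\tilde\chi$ as in the Introduction. Then $J\cap M=I_M$ and $e_{\chi_r}|_M=\tilde\chi^{-1}1_{I_{M,r}}$. By (1.0.1),
$$z_\tau^M*e_{\chi_r}|_M=q^{d/2}\,\tilde\chi^{-1}\sum_\nu z^M_\nu.\tag{6.2.1}$$
Here $\nu$ runs over the $M$-dominant elements of $W_0\mu$, and $z^M_\nu$ is the Bernstein function of $M$. Its support is $\mathrm{Adm}^M(\nu)$ [HR, Appendix]. Together with Proposition 6.1.1, this expresses $\phi_{\tau,\chi}$ in terms of Iwahori-level functions in every signature.

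*Proof of Proposition 1.0.2.* In the Drinfeld case, $\nu$ is non-zero in a single block of $M$, say of size $n'$. By [HR, (6.3.1)],
$$q^{(n'-1)/2}z^M_\nu(w)=(1-q)^{\ell_M(t_\nu)-\ell_M(w)}\qquad(w\in\mathrm{Adm}^M(\nu)).$$
Choose $Q$ so that $\nu$ is non-negative on the roots of $V$. The rows or columns of $J_V$ which meet this block are members of the standard lattice chain of the block, or of its dual. Since $w$ is admissible, conjugation by $g$ maps each of them into itself.

Hence $gJ_Vg^{-1}\subset J_V$, and $\Delta_Q(g)=q^{-(n-n')}$. As $d=n-1$, the result follows from Proposition 6.1.1 and (6.2.1). ∎

By [HR, Proposition 6.3.1], the exponent of $1-q$ is the codimension of the Kottwitz–Rapoport stratum. So the function has the same shape in every depth, with $I$ replaced by $J$.

## 7. Counting points formula

Let $\mathscr S_K$ be one of the PEL models of the Introduction, and let $\chi$ be a smooth character of $T(\mathbb Z_p)$.

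**Corollary 7.0.1.** *With the Haar measure on $G(L_r)$ giving $J_r$ volume $1$,*
$$\sum_{x\in\mathscr S_K(k_r)}\mathrm{Tr}\big(\tau,R\Psi(\mathbb L_\chi)_x\big)=\sum_{(\gamma_0;\gamma,\delta)}c(\gamma_0;\gamma,\delta)\,\mathrm O_\gamma(f^p)\,\mathrm{TO}_{\delta\sigma}(\phi_{\tau,\chi}),$$
*where the index set and the constants are those of Kottwitz [K].*

*Proof.* Let $\varphi$ be any function on $K_r\mu(p)K_r$ which is invariant under $\sigma$-conjugation by $K_r$. Kottwitz's description of $\mathscr S_K(k_r)$ expresses $\sum_x\varphi(\delta_x)$ as the right side above, with $\varphi$ in place of $\phi_{\tau,\chi}$ and with $\mathrm{vol}(K_r)=1$; cf. [Sc3]. The prismatic and crystalline Frobenius elements differ by an application of $\sigma$, which does not change the $\sigma$-conjugacy class.

By Theorem 1.0.1 we may take $\varphi=[K_r:J_r]\,\phi_{\tau,\chi}^\natural$. The index is absorbed by the change of measure. ∎

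The base change fundamental lemma for central functions in principal series blocks, which is the next step in the method, is the subject of [Li].

## 8. Principal congruence level

Here $r=1$. We write $K$ and $K^{(m)}$ for the groups of $\mathbb F_p$-points, and put $Z=K\mu(p)K$. For $h=1_{K^{(m)}}$ we have $\tilde h=h$, and $\phi_{\tau,h}$ is supported in $Z$. So Theorem 1.0.4 follows from the next proposition, since $z*1_K$ is a multiple of $z*1_{K^{(m-1)}}*1_K$.

**Proposition 8.0.1.** *Let $\mu$ be non-central, let $m\ge2$, and let $z$ lie in the Bernstein center of $G(\mathbb Q_p)$. If $z*1_{K^{(m)}}$ is supported in $Z$, then $z*1_{K^{(m-1)}}=0$.*

*Proof.* Let $y\in Z^{-1}$. Since $\mu$ is minuscule and $m\geq2$,
$$yK^{(m)}y^{-1}\subset K^{(m-1)}\subset yKy^{-1}.$$
By centrality, $z*1_{yK^{(m)}y^{-1}}$ is supported in $yZy^{-1}$. Convolving with $1_{K^{(m-1)}}$ shows that $z*1_{K^{(m-1)}}$ is supported in $yZy^{-1}$. In the same way it is supported in $Z$.

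So if this function is non-zero, there is $g\in Z$ with $y^{-1}gy\in Z$ for all $y\in Z^{-1}$. After conjugating by $K$ we may assume $g\in\mu(p)K$.

Let $U^-_\mu$ be the unipotent radical of $Q^-_\mu$, and take $y=u\mu(p)^{-1}$ with $u\in U^-_\mu(\mathbb Z_p)$. Then $y^{-1}g\in\mu(p)^2K$. An element of $K\mu(p)^2K$ has only one factorization in $Z\times^KZ$. But we have the two factorizations
$$y^{-1}g=y^{-1}\cdot g=(y^{-1}gy)\cdot y^{-1}.$$
Hence $y^{-1}gyK=y^{-1}K$, that is, $yK=g^{-1}K$. This is impossible, since $yK$ takes $p^d\ge2$ distinct values as $u$ varies. ∎
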